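\documentclass[11pt, letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}

\title[No power saving in B\'erard's estimates]{No power saving in B\'erard's estimates on manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Without conjugate points, the general bounds for the remainder in the Weyl law and for the sup norm of eigenfunctions improve by a logarithmic factor. We prove that they cannot be improved by any power. In every dimension $n\geq 2$, we construct a closed smooth manifold without conjugate points on which, along a sequence of frequencies $\lambda$, the remainder has size $\lambda^{n-1-o(1)}$ and some eigenfunctions have sup norm $\lambda^{(n-1)/2-o(1)}$.
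\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a closed smooth Riemannian manifold of dimension $n\geq 2$. Eigenfunctions are real and have $L^2$ norm one. We write $N(\lambda)$ for the number of eigenvalues of $-\Delta$ in $[0,\lambda^2]$, and
\[
R(\lambda)=N(\lambda)-(2\pi)^{-n}\vol(B^\ast M)\,\lambda^n .
\]
One always has $R(\lambda)=\OO(\lambda^{n-1})$, and $\|u\|_\infty=\OO(\lambda^{(n-1)/2})$ when $-\Delta u=\lambda^2u$. Both bounds are attained on the round sphere, where geodesics refocus. If they never do, one gains a logarithm.

\begin{theorem}[\cite{Ber,Bon}]\label{thm:old}
If $M$ has no conjugate points, then
\[
R(\lambda)=\OO\Big(\frac{\lambda^{n-1}}{\log\lambda}\Big),\qquad
\|u\|_\infty=\OO\Big(\frac{\lambda^{(n-1)/2}}{\sqrt{\log\lambda}}\Big).
\]
\end{theorem}

B\'erard treated surfaces and non-positive curvature, and Bonthonneau's lower bound for the $\Theta$ function gave the general case. The logarithm is the time during which one controls the wave group. It has not been improved, even for hyperbolic surfaces (see \cite{Zel}), and one may suspect that the truth is better by a power of $\lambda$. We show that, under the hypothesis of theorem \ref{thm:old}, it is not.

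\begin{theorem}\label{thm:new}
For every $n\geq2$ there is a closed $C^\infty$ Riemannian $n$-manifold without conjugate points, negatively curved outside one ball, with eigenfunctions $u_k$ of eigenvalues $\lambda_k^2\to\infty$ such that
\[
\|u_k\|_\infty=\lambda_k^{\frac{n-1}{2}-o(1)},\qquad
N(\lambda_k+\lambda_k^{-k})-N(\lambda_k-\lambda_k^{-k})=\lambda_k^{n-1-o(1)} .
\]
In particular, there is no $\epsilon>0$ for which $R(\lambda)=\OO(\lambda^{n-1-\epsilon})$.
\end{theorem}

The published lower bounds that we know for such manifolds miss these exponents by a fixed power. Rational flat tori have multiplicities at least of order $\lambda^{n-2}$. Some arithmetic surfaces have a remainder as large as $\lambda^{1/2}/\log\lambda$ \cite{Hej}, and some arithmetic $3$-manifolds have eigenfunctions as large as $\lambda^{1/2}$ \cite{RS}. For general negatively curved surfaces, the lower bound of \cite{JPT} on the remainder is logarithmic. The analogue of B\'erard's sup norm bound is known to be sharp for a toy model, the quantum cat map \cite{KK}.

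\begin{remark}
Eigenfunctions satisfy $\|u\|_q\geq c\lambda^{-n/q}\|u\|_\infty$. Thus the $u_k$ attain Sogge's exponent $\frac{n-1}2-\frac nq$, up to $o(1)$, for every $q\geq \frac{2(n+1)}{n-1}$. In this range, the logarithmic gains of \cite{HT,Bon,Zha} cannot be replaced by a power either. They were known to be sharp for spectral windows of width $1/\log\lambda$, but that says nothing about individual eigenfunctions.
\end{remark}

\begin{remark}
Our examples are not Anosov. We do not decide whether a power can be saved in negative curvature, nor whether the logarithms in theorem \ref{thm:old} are optimal.
\end{remark}

The metric is built in infinitely many stages, by means of the following lemma. From now on, $d=n-1$.

\begin{lemma}\label{lemma:main}
There are a closed manifold $(M,g_1)$ and two disjoint balls $\cB,\cZ\subset M$, with curvature at most $-1$ outside $\cB$. For each $k$ there is a class of symmetric $2$-tensors supported in $\cZ$, called perturbations of stage $k$, each of which has a size $p>0$. For some $k_0$ and $p_0$, the following holds.
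\begin{enumerate}
\item Take one perturbation of each stage $k\geq k_0$, with sizes $p_{k_0}\leq p_0$ and $p_{k+1}\leq p_k/2$. If their sum converges in $C^\infty$, then adding it to $g_1$ gives a metric without conjugate points.
\item Let $k\geq k_0$, and suppose that small perturbations of earlier stages have been added to $g_1$. One can add a perturbation of stage $k$, of arbitrarily small size and $C^k$ norm, so that the new metric has an arbitrarily large eigenvalue $\lambda^2$ with two properties. Every eigenfunction for $\lambda^2$ satisfies $\|u\|_\infty^2>\lambda^{d(1-5/k)}$, and more than $\lambda^{d(1-5/k)}$ eigenvalues $\mu$ satisfy $|\mu-\lambda^2|<\lambda^{-k}$.
\end{enumerate}
\end{lemma}

Under $C^2$ convergence of metrics, eigenvalues converge and eigenfunctions subconverge uniformly. Hence the two properties in (2) survive small perturbations. Theorem \ref{thm:new} follows by taking each stage small enough in terms of the previous ones.

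Here is the idea behind lemma \ref{lemma:main}. The ball $\cB$ contains a lens that turns expanding horospheres exactly into contracting ones. It cancels the hyperbolicity along infinitely many geodesics joining two closed geodesics. A long stay near these closed geodesics amplifies very small perturbations in $\cZ$. We use this to split a beam, send its pieces along different homotopy classes, and recombine them. The resulting circuit carries out a quantum cat map of short period, so waves refocus by interference although geodesics never do.

The lens is a hyperbolic version of Luneburg's \cite{Lun}. Focusing regions in manifolds without conjugate points appear in \cite{Gul,BBB,Bur}, and extensions by very negatively curved collars in \cite{CEG}. Amplification near tangencies is familiar from \cite{GTS}. Short periods of quantum cat maps were exploited in \cite{BDB,FND,KK}. Our correction of jets is in the spirit of \cite{KT}, and the last step uses eigenvalue velocities, as Hassell did for the stadium \cite{Has}.

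\section{Proof}

\subsection{A track in a negatively curved manifold}

Consider the directed graph formed by the cycle
\[
\mathsf a\to\mathsf b\to\mathsf b'\to\mathsf a'\to\mathsf e'\to\mathsf e\to\mathsf a,
\]
one loop at each of $\mathsf a,\mathsf a'$, and two loops, labelled $0$ and $1$, at each of $\mathsf b,\mathsf b'$. Choose a small absolute constant $\rho$, then $\theta_0\ll\rho$, then a large $T$.

Draw the half-edges at each vertex as a star of distinct geodesic segments of length $T$ in the hyperbolic plane. At $\mathsf e$ and $\mathsf e'$ the two segments are perpendicular. At the other vertices, all the arrows point within $\theta_0$ of one direction. The primed stars are copies of the unprimed ones, with arrows reversed. Thicken each star by $\rho$, round off the re-entrant corners, cut perpendicularly at the tips, and glue along the cuts, respecting orientations.

This gives a compact hyperbolic surface $\Sigma$ with smooth boundary, in which the middle of each edge is a long straight strip. It has an isometric involution $\sigma$ that exchanges primed and unprimed vertices, reverses the arrows, and is a half-turn about the midpoint $o$ of $\mathsf b\to\mathsf b'$.

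If $n=2$, let $\Omega=\Sigma$. If $n\geq3$, give $\Sigma\times\R^{n-2}_\nu$ the hyperbolic metric in which $\Sigma$ is totally geodesic and $\nu$ is a normal coordinate. Solve $\Delta F=1$ on $\Sigma$ with $F|_{\partial\Sigma}=0$, put $\Omega=\{|\nu|^2+\epsilon F\leq0\}$, and extend $\sigma$ by $\nu\mapsto-\nu$. On a $2$-plane at an angle $\theta$ from the directions of $\Sigma$, the Hessian of $|\nu|^2+\epsilon F$ has trace at least $c\theta^2+\epsilon(1/2-C\theta)$. This is positive for small $\epsilon$. So any two principal curvatures of $\partial\Omega$ have a positive sum.

For a metric of curvature at most $-1$, let $-1-\kappa(x)$ be the largest sectional curvature at $x$. We call a geodesic segment \emph{quiet} if $\int\kappa\leq20$ on each of its subsegments of length at most $1$.

\begin{lemma}\label{lemma:track}
$\Omega$ embeds isometrically in a closed manifold $(M,g_0)$ of curvature at most $-1$, with the following properties.
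\begin{enumerate}
\item Adding a collar to $\Omega$ gives a domain $\Omega_1$ with convex boundary, on which $\sigma$ acts isometrically. It is $3$-bi-Lipschitz to a hyperbolic neighbourhood of the graph, of thickness at most $4\rho$.
\item A quiet segment that meets $\Omega$ stays in $\Omega_1$. If its length is at least $1$, then, up to reversal, it runs almost parallel to a directed path of the graph, and it does not get past $\mathsf e$ or $\mathsf e'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the hyperbolic metric to an outer collar as $dr^2+k_r$, and let $s_i$ be the principal curvatures of the level sets. Fix a small $r_0$ and a smooth convex function $\psi_0$, equal to $e^{-1/r}$ on $(0,r_0]$ and to $r-r_1$ for $r\geq2r_0$. Put $\psi=a\psi_0$ with $a$ large, and consider $dr^2+e^{2\psi}k_r$. By the Gauss and Codazzi equations, its curvature operator is diagonal in a principal frame. The radial and tangential eigenvalues are
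\begin{gather*}
-1-\psi'^2-\psi''-2s_i\psi',\\
-1-\psi'^2-(s_i+s_j)\psi'+(1-e^{-2\psi})(1-s_is_j).
\end{gather*}
On $(0,r_0]$ we have $\psi''\gg\psi'$ and $\psi\leq r_0\psi'$. Hence $\kappa\geq\psi'^2$ there, for every $a$. On $[r_0,4r_0]$ the curvature is at most $-ca^2+\OO(a)$, and this remains true if $k_r$ is replaced by a family that stays bounded and non-degenerate in $C^2$.

To close up, choose a closed hyperbolic manifold with a convex cocompact cover $Y$ diffeomorphic to the interior of $\Omega$. For $n=2$, use the double of $\Sigma$. For $n\geq3$, $\Omega$ is an orientable handlebody, and we use a classical Schottky subgroup of an arithmetic lattice of simplest type. Geometrically finite subgroups of these lattices are separable \cite{Sco,BHW}, so every compact part of $Y$ embeds in a closed hyperbolic manifold.

The end of $Y$ has a metric $dR^2+e^{2R}(k_\infty+e^{-2R}k'+e^{-4R}k'')$. Multiply it by $a^{-2}$ and set $R=a(r-r_1)+\log a$. On $[2r_0,4r_0]$ it becomes $dr^2+e^{2\psi}\tilde k_r$, where $\tilde k_r\to k_\infty$ in $C^2$ as $a\to\infty$. Interpolate from $k_r$ to $\tilde k_r$ on $[2r_0,3r_0]$, and attach the rest of the rescaled closed manifold. This defines $(M,g_0)$.

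Let $\Omega_1=\Omega\cup\{\psi\leq1\}$. It lies in $\{r<r_0\}$, and $\psi'\geq1/r_0$ on its boundary. This gives (1).

Along a geodesic in $\Omega_1$ we have $\int\kappa\geq\int\psi'|d\psi|\geq r_0^{-1}\int\psi|d\psi|$. Also, each quiet unit segment in $\Omega_1$ has a point where $\psi\leq5r_0$. Starting from $\Omega$, we deduce that $\psi=\OO(\sqrt{r_0})$ all along a quiet segment. For the hyperbolic metric, this segment has speed close to $1$ and acceleration $\OO(\psi')$, so the acceleration is bounded in $L^2$ on unit intervals. Its direction is therefore $\frac12$-H\"older, with an absolute constant.

Suppose that at some point it makes an angle at least $1/10$ with the half-edges nearby. It then remains transverse to them for a time independent of $\rho$. But it crosses their $4\rho$-neighbourhoods, of which there are at most six, in time $\OO(\rho)$. This is impossible for small $\rho$. By continuity, the segment can neither turn back nor take a right angle.
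\end{proof}

A directed path that avoids $\mathsf e$ and $\mathsf e'$ stays within $\OO(\theta_0)$ of a geodesic, which therefore lies in the interior of $\Sigma$. Let $\gamma_-$ and $\gamma_+$ be the closed geodesics given by the loops at $\mathsf a$ and $\mathsf a'$. For a finite word $w$ in $\{0,1\}$, the \emph{channel} $w$ is the geodesic ray that is backward asymptotic to $\gamma_-$, takes the edge $\mathsf a\to\mathsf b$, follows the loops prescribed by $w$, and ends at $o$.

Develop the track into the upper half-space $\{(x,z):x\in\R^d,\ z>0\}$, so that $\gamma_-$ is the upward vertical axis and $\Sigma$ goes into the $(x_1,z)$-plane. Put
\[
(y,e^{-t})=\frac{2(x,z)}{|x|^2+z^2},\qquad\text{so that}\qquad g_0=dt^2+e^{2t}dy^2 .
\]
The channel $w$ is a line $y=\eta_w\in\R e_1$. It ends at a lift $o_w=(t_w,\eta_w)$ of $o$, with $t_w\leq C(1+|w|)$.

Let $\cB$ be the ball $\{\sinh\dist(\cdot,o)\leq\varrho_0\}$, with $\varrho_0$ small, and put $r_w=\varrho_0e^{-t_w}$. The line $y=\eta$ meets the lift of $\cB$ at $o_w$ exactly when $\eta$ lies in the Euclidean ball $D(\eta_w,r_w)$. The lines over $D(\eta_w,4r_w)$ all follow the route $w$, so these balls are pairwise disjoint.

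When $w$ begins with more and more zeros, $r_w\to0$ and $\eta_w$ tends to a limit $\eta_\infty$. Let $\cZ$ be a small ball around the point $(t_0,\eta_\infty)$ at which the limiting line crosses the middle of $\mathsf a\to\mathsf b$. Fix a box $\{|t-t_0|\leq2\delta_0,\ |y-\eta_\infty|\leq\delta_0\}$ in $\cZ$. The \emph{words of stage} $k$ are those that begin with $0^{m_0+k}1$. Here $m_0$ is so large that their balls $D(\eta_w,4r_w)$ lie in $D(\eta_\infty,\delta_0)$.

We also need a way back. The \emph{return geodesic} goes from $\gamma_+$ to $\gamma_-$ in the homotopy class of $\mathsf a'\to\mathsf e'\to\mathsf e\to\mathsf a$. It stays in $\Omega_1$ by convexity, and $\sigma$ reverses it by uniqueness. It avoids $\cB$ and $\cZ$. Indeed, the universal cover of $\Omega_1$ is a thickened tree, and a minimizing geodesic cannot make a long excursion into a side branch through a neck of diameter $\OO(\rho)$.

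\subsection{Lenses and conjugate points}

Along a geodesic we use the Riccati equation $\mathbb U'+\mathbb U^2+\mathbb K=0$, where $\mathbb K=R(\cdot,\dot\gamma)\dot\gamma$. We first modify the metric in $\cB$.

\begin{lemma}\label{lemma:cap}
There is a rotationally symmetric modification $g_1$ of $g_0$ in $\cB$, which deflects geodesics by $\OO(\varrho_0)$, with these properties.
\begin{enumerate}
\item A Riccati solution equal to $I$ on entering $\cB$ stays finite in $\cB$, and is at least $-I$ on leaving.
\item View $\cB$ in hyperbolic space. A geodesic with angular momentum at most $\varrho_0/2$ about $o$ has antipodal endpoints at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $g_1=a(\varrho)^2d\varrho^2+\varrho^2g_{S^d}$, with $a=(1+\varrho^2)^{-1/2}+\varrho^2b(\varrho)$. This metric is hyperbolic where $b=0$. A geodesic of angular momentum $\omega>0$ sweeps out the angle
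\[
\Xi(\omega)=2\int_\omega^\infty\frac{\omega\,a(\varrho)\,d\varrho}{\varrho\sqrt{\varrho^2-\omega^2}}
=\pi-2\arctan\omega+\omega\int_\R b\big(\sqrt{\omega^2+s^2}\big)ds .
\]
Let $\chi_0\in C_c^\infty(-1,1)$ be even, equal to $1$ on $[0,1/2]$, and non-increasing on $[0,1]$. Abel inversion gives a smooth even function $b$, supported in $(-\varrho_0,\varrho_0)$, such that
\[
\Xi(\omega)=\pi-2\big(1-\chi_0(\omega/\varrho_0)\big)\arctan\omega .
\]
This proves (2). By scaling, $b^{(j)}=\OO(\varrho_0^{-1-j})$. So in $\cB$ the Christoffel symbols are bounded, the curvature is $\OO(1/\varrho_0)$, and geodesics have length $\OO(\varrho_0)$.

The solution in (1) comes from the geodesics with a common backward endpoint. By the bounds just given, its Jacobi fields change by a factor $1+\OO(\varrho_0)$ in $\cB$, so they do not vanish there. By symmetry they split into fields in the plane of the geodesic and fields normal to it. After $\cB$ each has the form $\alpha e^t+\alpha'e^{-t}$, where $\alpha$ is a positive multiple of $-\Xi'(\omega)$ or of $\sin\Xi(\omega)$, respectively. Both are non-negative, so $\mathbb U\geq-I$. The case $\omega=0$ follows by continuity.
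\end{proof}

Fix $0\leq\chi\in C_c^\infty(t_0,t_0+\delta_0)$ with integral $1$. A \emph{perturbation of stage $k$ and size $p$} is a smooth tensor
\[
\big((1+\chi(t)V(y))^2-1\big)dt^2+g',\qquad V=\sum_wV_w,
\]
subject to the following conditions. The sum is over finitely many words of stage $k$, called \emph{stations}, with $r_w\geq p^{1/10}$. Each \emph{lens} $V_w$ is supported in $D(\eta_w,3r_w)$. The tensor $g'$ is supported in the box, over the balls $D(\eta_w,r_w)$ of the stations. Finally,
\begin{equation}\label{eq:admissible}
\|V\|_{C^3}\leq p^{1.9},\qquad \|g'\|_{C^3}\leq p^3,\qquad \nabla^2V_w\geq p^2I\ \text{ on }D(\eta_w,2r_w).
\end{equation}

\begin{proof}[Proof of lemma \ref{lemma:main} (1)]
We show that the index form of each complete geodesic is non-negative on compactly supported normal fields $X$. The geodesic consists of passages through $\cB$ or $\cZ$, separated by gaps on which the metric is $g_0$.

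Consider a gap $[t_-,t_+]$ that is not quiet. Let $\tau_\pm$ be the length of its longest quiet subsegment with endpoint $t_\pm$. We claim that the gap contributes at least
\begin{equation}\label{eq:gap}
(1+\tfrac12e^{-2\tau_-})|X(t_-)|^2+(1+\tfrac12e^{-2\tau_+})|X(t_+)|^2 .
\end{equation}
Among the subintervals of length at most $1$ on which $\int\kappa\geq10$, let $s_+$ be the largest left endpoint and $s_-$ the smallest right endpoint. Splitting an interval on which $\int\kappa>20$ shows that $s_-\leq s_+$. Also, $[s_+,t_+]$ is quiet.

Solve $v'=1+\kappa-v^2$ with $v(s_+)=0$. Then $v$ reaches $2$ on the subinterval starting at $s_+$, and therefore $v(t_+)\geq1+\frac12e^{-2\tau_+}$. Since $|X'|^2+(1+\kappa)|X|^2\geq(v|X|^2)'$, we get the second term of \eqref{eq:gap}. The first term is symmetric. For a half-infinite gap, quiet or not, the bound holds at the finite end.

Now gather into groups the passages that are joined by quiet gaps. Such a gap stays in $\Omega_1$ and has length at least $1$, because the two balls are convex. A directed path avoiding $\mathsf e,\mathsf e'$ crosses each of $\mathsf a\to\mathsf b$ and $\mathsf b\to\mathsf b'$ at most once. Up to reversal, a group is thus a single passage, or a passage through $\cZ$ followed by one through $\cB$, in the direction of the arrows.

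Let $\tau$ be the length of the quiet part of the gap just before the group. By \eqref{eq:gap}, it is enough to show that the Riccati solution starting at $(1+\frac12e^{-2\tau})I$ stays finite on the group and ends with $\mathbb U\geq-I$. For a single passage this is clear from lemma \ref{lemma:cap} and \eqref{eq:admissible}. For a double passage we only need $\mathbb U\geq I$ on leaving $\cZ$, since this inequality persists in curvature at most $-1$.

Let $\theta$ be the angle between the geodesic and $\partial_t$ on entering $\cZ$. The preceding quiet segment runs at bounded distance from the lift of $\gamma_-$. Comparison with curvature $-1$ gives $\theta\leq Ce^{-\tau}$, so we start with $\mathbb U\geq(1+c\theta^2)I$. If the passage meets no perturbation, we are done. Otherwise, let $p$ be the largest size that it meets. Then $\mathbb K=-I+\OO(p^{1.9})$ on the passage, which settles the case $\theta\geq p^{1/2}$.

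If $\theta\leq p^{1/2}$, then $y$ stays within $\OO(p^{1/2})\ll r_w$ of a point $\eta\in D(\eta_w,3r_w)$, where $w$ is a station of that perturbation. So the geodesic meets no other station, and it follows the channel $w$. As it hits $\cB$, we have $\eta\in D(\eta_w,2r_w)$.

The lens turns the solution $t$ of the eikonal equation into $t+V(y)$, to first order in $V$. The level sets of this function have shape operator $I+e^{-2t}\nabla^2V$, again to first order. Passing from the line $y=\eta$ to our geodesic changes $\mathbb K$ by $\OO(p^{1/2}p^{1.9})$. Hence, on leaving $\cZ$,
\[
\mathbb U\geq I+e^{-2t}\nabla^2V(\eta)-\OO(p^{2.4})\geq I .\qedhere
\]
\end{proof}

\subsection{A periodic quantum map}

We now describe the map that the lenses will reproduce. Fix $B\geq1$ and an even integer $P\geq12$, and let the even integer $K$ tend to infinity. Define
\[
b_0=0,\quad b_1=1,\quad b_{m+1}=Kb_m-b_{m-1},\qquad Q=b_P/2\asymp K^{P-1}.
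\]
Then $Q$ is an integer. Put $\tau=B/K$ and $K_1=K/(B(B+2))$. Let $\mathcal C_j$ and $\mathcal T$ be unitary operators on $L^2(\R^d)$ whose kernels are constant multiples of $e^{2\pi iQ\varphi(x,x')}$, where $\varphi$ is, respectively,
\begin{equation}\label{eq:model}
\begin{gathered}
K_1\Big(\tfrac{B+1}2\big|x-\tfrac jK\big|^2+\tfrac{B+1}2\big|x'-\tfrac jK\big|^2-\big(x-\tfrac jK\big)\cdot\big(x'-\tfrac jK\big)\Big),\\
\frac1{1-\tau^2}\Big(\tfrac\tau2|x|^2+\tfrac\tau2|x'|^2-x\cdot x'\Big).
\end{gathered}
\end{equation}
Here $j\in\Z^d$ and $|j|_\infty\leq K$. In this subsection, the Planck constant is $1/(2\pi Q)$.

\begin{lemma}\label{lemma:model}
For suitable constants in these kernels, there are a Hilbert space $\mathcal E$ of dimension at least $cQ^d$ and linear maps $\mathcal E\ni\psi\mapsto\phi_{m,j}\in L^2(\R^d)$, $m\in\Z/2P\Z$, for which the following holds up to $\OO(K^{-\infty})\|\psi\|$.
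\begin{enumerate}
\item The sum $\phi_m=\sum_j\phi_{m,j}$ has norm $\|\psi\|$, and $\phi_{m+1}=\mathcal T\sum_j\mathcal C_j\phi_{m,j}$.
\item Both $\phi_{m,j}$ and $\mathcal C_j\phi_{m,j}$ are microlocalized where $|Kx-j|_\infty\leq1/10$ and the frequency is bounded.
\item For some unit vector $\psi$, the function $\phi_0$ vanishes outside $\OO(K^{2d})$ cubes of side $K/Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By taking tensor powers, we may assume $d=1$. Let $\hat\xi=(2\pi iQ)^{-1}\partial_x$. Let $\mathcal F$ have kernel $Q^{1/2}e^{-2\pi iQxx'}$, and let $M_j=e^{2\pi iQ(Kx^2/2-jx)}$. Identify $\psi\in\ell^2(\Z/Q\Z)$ with the distribution $\sum_{a\in\Z}\psi_a\delta_{a/Q}$. By Poisson summation, all the operators $\mathcal FM_j$ act on these distributions as one and the same unitary $U$, a quantum cat map. Put
\[
\hat x_m=b_{m+1}x+b_m\hat\xi,\qquad Y_m=e^{2\pi i\hat x_m}=U^{-m}Y_0U^m .
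\]

The action of the translation $e^{2\pi i(lx+l'\hat\xi)}$ depends only on $(l,l')$ modulo $2Q$. Modulo $2Q$ we have $b_{P+m}\equiv-b_{P-m}$. So $b_m$ has period $2P$ modulo $2Q$, and it has a representative of modulus at most $b_{P-1}\leq4Q/K$. In particular $U^{2P}$ commutes with $Y_0$ and $Y_{-1}$, and is a scalar. We multiply $\mathcal F$ by a constant to have $U^{2P}=I$. The operator
\[
H=\sum_{m=0}^{2P-1}(2-Y_m-Y_m^\ast)\geq0
\]
commutes with $U$. Let $\varepsilon=1/(100B)$, and let $\mathcal E$ be the spectral subspace $\{H\leq\varepsilon^2\}$.

\emph{Dimension.} We have $b_{m+1}b_l-b_mb_{l+1}=b_{l-m}$. Thus any fixed word in the $Y_m^{\pm1}$ is $1+\OO(1/K)$ times a translation with $l,l'=\OO(Q/K)$. Its normalized trace is $0$ or $1+o(1)$, and it is $1+o(1)$ if each $Y_m$ has total exponent zero. Expanding the exponential gives, for fixed $s\geq1$,
\[
\liminf_{K\to\infty}Q^{-1}\Tr e^{-sH}\geq\Big(\int_0^1e^{-s(2-2\cos2\pi x)}dx\Big)^{2P}\geq cs^{-P}.
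\]
For large $s$ this exceeds $e^{-s\varepsilon^2/2}$. So $H$ has at least $cQ$ eigenvalues below $\varepsilon^2/2$.

\emph{Localization.} Let $H\psi=\mu\psi$ with $\mu\leq\varepsilon^2$, and let $S=\{a:\dist(a/Q,\Z)\geq\varepsilon/2\}$. Since $H\geq4\sin^2(\pi a/Q)$, the compression $H_S-\mu$ has its spectrum in $[3\varepsilon^2,8P]$. We have
\[
1_S\psi=-(H_S-\mu)^{-1}1_SH1_{S^c}\psi ,
\]
and $H$ moves supports by at most $4Q/K$. Approximate the inverse by a polynomial of degree $\varepsilon K/10$. This shows that $\psi_a=\OO(K^{-\infty})\|\psi\|$ when $\dist(a/Q,\Z)\geq\varepsilon$.

Let $\chi_1\in C_c^\infty(-2\varepsilon,2\varepsilon)$ be even and equal to $1$ on $[-\varepsilon,\varepsilon]$. As $U$ preserves $\mathcal E$, we obtain, for every $m$ and every $\psi\in\mathcal E$,
\begin{equation}\label{eq:digits}
\sum_{j\in\Z}\chi_1(\hat x_m-j)\psi=\psi+\OO(K^{-\infty})\|\psi\|.
\end{equation}

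\emph{Passage to the line.} Define
\[
\Phi\psi=Q^{-1/2}\chi_1(\hat x_0)\chi_1(\hat x_{-1})\psi,\qquad \Phi_j\psi=\chi_1(\hat x_1-j)\Phi\psi .
\]
Conjugating the cutoffs gives the exact identity
\[
\mathcal FM_j\Phi_j\psi=Q^{-1/2}\chi_1(\hat x_0)\chi_1(\hat x_{-1})\chi_1(\hat x_{-2}-j)U\psi .
\]
By \eqref{eq:digits}, up to negligible errors, $\sum_j\Phi_j\psi=\Phi\psi$ and $\sum_j\mathcal FM_j\Phi_j\psi=\Phi U\psi$. The terms with $|j|>K$ are negligible. Poisson summation and \eqref{eq:digits} also give $\Phi\psi(a/Q)=Q^{1/2}\psi_a$ for $|a|\leq Q/2$. By the sampling theorem, $\|\Phi\psi\|=\|\psi\|$ up to the same errors.

Let $\mathcal R=e^{-\pi iQ\tau\hat\xi^2}$, and set
\[
\phi_{m,j}=\mathcal R^{-1}\Phi_jU^m\psi,\qquad \mathcal C_j=\mathcal RM_j\mathcal R,\qquad\mathcal T=\mathcal R^{-1}\mathcal F\mathcal R^{-1}.
\]
Gaussian integration gives the phases \eqref{eq:model}, and (1) follows. For $\phi_{m,j}$ the position is $x_0+\tau x_{-1}$, and for $\mathcal C_j\phi_{m,j}$ it is $x_0+\tau(x_1-j)$. Here $Kx_0=x_1+x_{-1}$, and $|x_1-j|,|x_{-1}|\leq2\varepsilon$. This gives (2).

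For (3), let $f$ be smooth, equal to $1$ on $[0,\varepsilon^2/2]$ and to $0$ beyond $\varepsilon^2$. Since $\Tr f(H)^2\geq cQ$, some unit eigenvector $\psi'$ of the translation $e^{2\pi i(Kx-B\hat\xi)}$ has $\|f(H)\psi'\|\geq c$. Take $\psi$ proportional to $f(H)\psi'$, and approximate $f$ by a polynomial of degree $K^{1/(4P)}$. Up to $\OO(K^{-\infty})$, the vector $\psi$ is a combination of at most $K$ translates of $\psi'$. Each of them is again an eigenvector, so its image under $\mathcal R^{-1}$ is supported on a coset of $K^{-1}\Z$. Finally, $\mathcal R^{-1}\Phi\mathcal R$ is a compactly microlocalized pseudodifferential operator, and (3) follows by pseudolocality.
\end{proof}

\subsection{Waves on the track}

We fix a large $k$ and begin the proof of lemma \ref{lemma:main} (2). Let $L=k+n+10$. With an integer $\ell$ to be chosen, and $K\to\infty$, our parameters will satisfy
\begin{equation}\label{eq:parameters}
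W\asymp K^{-\ell},\quad p\asymp W^{20k},\quad P=20k^2\ell,\quad h\asymp p^{k+2}W^2,\quad\hbar=h/p^2 .
\end{equation}
Here $W$ is the width of the beams and $h$ is the wavelength. We take for $p$ a power of $e^{-\operatorname{length}(\gamma_-)}$, so that dilation by $p$ is a deck transformation. Fix an integer $D$, depending only on $k$ and $n$, such that $W^{D/2}\leq h^{L+10}$.

We write $X\lesssim Y$ if $|X|\leq K^CY$ for large $K$, with $C$ \emph{independent of $\ell$}. Only finitely many such exponents will occur. We choose $\ell$ last, so that all the factors $K^C$ are at most $W^{-1/10}$. We only use words of length $\OO(\log K)$, so that $1/r_w\lesssim1$.

For $\xi\in\R^d$, consider the Busemann function
\begin{equation}\label{eq:beta}
\beta=\log\frac{|x-\xi|^2+z^2}{2z}=t+\log\Big(1-y\cdot\xi+\tfrac14|\xi|^2\big(|y|^2+e^{-2t}\big)\Big).
\end{equation}
The Poisson transform
\[
\cP f=h^{-d/2}\int e^{(i/h-d/2)\beta(\cdot,\xi)}f(\xi)\,d\xi
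\]
solves $-\Delta u=(h^{-2}+d^2/4)u$ exactly in hyperbolic space. If $f$ is microlocalized near $(\xi,\eta)$, then $\cP f$ is microlocalized along the geodesic $\{-\partial_\xi\beta=\eta\}$, which issues from $\xi$. On a fixed ball crossed by this geodesic, its norm is comparable to $\|f\|$.

In these coordinates, $(0,\eta)$ is the line $y=\eta$, and $(\xi,0)$ is forward asymptotic to $\gamma_-$. Let $(\xi_\ast,0)$ be a lift of the end of the return geodesic. On the primed half of the track we use the mirror transform $\cP'f=\overline{\cP\bar f}\circ\sigma$. There $(\xi,\eta)$ stands for the reversed $\sigma$-image of the geodesic $(\xi,-\eta)$.

We use the following standard facts; see \cite[\S\S3--4]{SZ} and \cite{Zwo}. Suppose that a geodesic leaves a hyperbolic chart and later enters another one.
\begin{itemize}
\item The function $\cP f$ continues along it as a solution modulo $\OO(h^\infty)$. In the second chart it is the Poisson transform of $Ff$, where $F$ is a Fourier integral operator that quantizes the Poincar\'e map.
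\item The phase and the classical amplitude of $F$ depend smoothly on the metric. Under a variation $\dot g$, the operator $-ihF^{-1}\dot F$ is pseudodifferential, with principal symbol $\frac12\int\dot g(\dot\gamma,\dot\gamma)$.
\item $F$ is microlocally unitary, by conservation of flux. Indeed, letting $z\to0$ shows that the flux of $\cP f$ is a fixed multiple of $\|f\|^2$.
\end{itemize}
We apply these facts only in $\cB$, in $\cZ$, and on a fixed compact part of the return geodesic. Elsewhere the propagation is exact. Our cutoffs and changes of chart lose at most $p^{-C}$ per derivative, with $C$ absolute, while $h\leq p^k$. So they fall within the usual calculus of slightly exotic symbols. In particular, a wave is $\OO(h^\infty)$ outside the $h^{1/4}$-neighbourhood of its rays, and it only sees the metric in that neighbourhood.

We now rescale. Write $\xi=p\xi_\ast+p^2\zeta$, and represent $f$ by
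\[
\hat f(y)=(2\pi h)^{-d/2}\int e^{-iy\cdot(\xi-p\xi_\ast)/h}f(\xi)\,d\xi .
\]
For the Planck constant $\hbar$, the position is $y=\eta$ and the frequency is $-\zeta$. A \emph{beam} at the station $w$ is a function $\hat f$ microlocalized within $W^{1/2}$ of a centre $(y^\ast,\zeta^\ast)$, where $|y^\ast-\eta_w|\leq r_w/4$ and $\zeta^\ast\lesssim1$. We write $\approx$ for equality on beams up to $\OO(h^{L+5})$.

For a real symbol $q$, cut off near the centre, put $E(q)=\exp(i\Op^w_\hbar(q)/\hbar)$. If $\partial^\alpha q=\OO(p^{1/2}K^{C|\alpha|})$, then $E(q)$ moves rays by much less than $W/K$. We have three rules for such symbols.
\begin{itemize}
\item[(a)] By Duhamel's formula and the choice of $D$, we may replace $q$ by its Taylor polynomial of degree $D$ at the centre. From now on $q$ is such a polynomial, and $|q|$ is its largest coefficient.
\item[(b)] Conjugation by an affine metaplectic operator composes $q$ with the corresponding affine map.
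\item[(c)] $E(q)E(q')\approx E(q'')$, where $q''=q+q'+\OO(|q||q'|)$ depends polynomially on $q,q'$ and $\hbar$.
\end{itemize}
Rule (c) is the Campbell--Hausdorff series for the Moyal bracket. It can be truncated because $|q|$ and $|q'|$ are bounded by a positive power of $h$.

For the same reason, we can use the truncated Magnus expansion. Consider a smooth family of microlocally unitary Fourier integral operators, equal to $I$ at the parameter $0$. When the parameter is bounded by a positive power of $h$, the operator is the exponential of a pseudodifferential generator, up to any prescribed power of $h$. The symbol of the generator is real, depends smoothly on the parameter, and vanishes at $0$.

\begin{lemma}\label{lemma:steps}
The following holds on beams, with polynomials $q\lesssim p$ whose derivatives with respect to $V$, $\epsilon$ and $\log h$ are $\lesssim1/p$.
\begin{enumerate}
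\item Suppose that, near the beam, the lens $V$ is a polynomial of degree at most $D$ with coefficients $\lesssim p^2$. Then it acts as $\approx e^{iV(y)/h}E(q)$.
\item For $|\epsilon|\leq p^2$, pull-back by the isometry $I_\epsilon(t,y)=(t-\epsilon,\eta_w+e^\epsilon(y-\eta_w))$ acts as $\approx e^{-i\epsilon/h}E(q)$.
\item Consider the trip from the station $w$ through $\cB$, along $\gamma_+$, the return geodesic and $\gamma_-$, back to $\cZ$. It acts as $\approx\mathcal I_wE(q)$, provided that $\mathcal I_w$ maps the beam to a beam at some station. Here $\mathcal I_w$ is unitary, with kernel a constant multiple of $e^{iS(2\eta_w-y,\,y')/\hbar}$, where
\[
S(\bar y,y')=\tfrac12\mathbb G\bar y\cdot\bar y+\mathbb L\bar y\cdot y'+\tfrac12\mathbb Gy'\cdot y' .
\]
The matrices $\mathbb G$ and $\mathbb L$ are symmetric and depend only on $g_0$, and $\mathbb L$ is invertible.
\item Let $t_1=t_0-\delta_0$. For $|t'|\leq2$, we have $\cP f(t_1+ht',\cdot)\approx e^{i\varphi(y)}A_{t'}E(q)\hat f$. Here $\varphi$ is real, the $A_{t'}$ form a smooth bounded family of $\hbar$-pseudodifferential operators, and $q=q_\ast$ is independent of $t'$.
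\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $F_V$ be the transfer operator. Apply the Magnus expansion to $e^{-iV(hD_\xi)/h}F_V$, with the coefficients of $V$ as parameters. The first variation of length along the geodesic $(0,\eta)$ is $V(\eta)$. Therefore the generator has symbol $\OO\big(|V|(|\xi|+|V|+h)\big)$. Rescaling substitutes $\xi=p\xi_\ast+p^2\zeta$ and divides the symbol by $p^2$. This gives the stated bounds.

(2) The proof is the same, since the Hamiltonian that generates the pull-back equals $-1$ on $\{\xi=0\}$.

(3) Put $\eta_w(\xi)=-\partial_\xi\beta(o_w,\xi)$. The angular momentum about $o_w$ is a linear function of $\eta-\eta_w(\xi)$, and it is conserved. By lemma \ref{lemma:cap} (2), the geodesic $(\xi,\eta)$ therefore leaves $\cB$ with the mirror coordinates $(\xi,\eta-2\eta_w(\xi))$. So the transfer operator is $e^{2i\beta(o_w,\xi)/h}$ times a unitary pseudodifferential operator.

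In the ball model centred at $o_w$, this last operator does not depend on $w$. In our coordinates it is thus $e^{i\Op(a_w)}$, with $a_w$ real and $\partial^\alpha a_w=\OO(K^{C|\alpha|})$. This is $E(\hbar a_w)$. Moreover, by \eqref{eq:beta},
\[
2p^{-2}\beta(o_w,p\xi_\ast+p^2\zeta)=\text{const}-2\eta_w\cdot\zeta+\OO(p).
\]
Up to a constant and a factor $E(q)$, the ball $\cB$ thus acts as the translation $y\mapsto y-2\eta_w$.

Next, apply the deck dilations by $1/p$ at $\gamma_+$ and at $\gamma_-$. They act exactly on Poisson transforms, and send $(p\xi_\ast+p^2\zeta,\eta)$ to $(\xi_\ast+p\zeta,p\eta)$. By the symmetry $\sigma$, the Poincar\'e map of the return geodesic sends $(\xi_\ast,0)$ to $(\xi_\ast,0)$. So the rest of the trip is one fixed Fourier integral operator, magnified by $1/p$ in all directions around that point. Apart from a constant factor, this is a family of $\hbar$-Fourier integral operators that is smooth in $p$. At $p=0$ it is the metaplectic operator of the linearized Poincar\'e map.

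The curvature is negative along the return geodesic, so the linearized map takes $\{\eta=0\}$ to a subspace transverse to $\{\eta=0\}$. It therefore has a generating function $S(\bar y,y')$, where $\bar y$ is minus the mirror coordinate $\eta$. The mixed Hessian of $S$ is invertible. Since $\sigma$ reverses the return geodesic, $S(\bar y,y')=S(y',\bar y)$.

(4) By \eqref{eq:beta}, at $t=t_1$ the phase $\beta/p^2$ is the sum of a function of $y$, of $-y\cdot\zeta$, and of a smooth term $\OO(p)$. Let $E(q_\ast)$ quantize the canonical transformation generated by the last two terms. The shift by $ht'$ only changes the amplitude.
\end{proof}

\subsection{The circuit}

We first ignore the factors $E(q)$, and call the operators that remain \emph{ideal}. Write $V=p^2v$. Along a sequence of stations $w_i$, the ideal operator is an oscillatory integral with phase
\[
\sum_i\Psi_i(y_i)+\sum_i\mathbb L(2\eta_{w_i}-y_i)\cdot y_{i+1}.
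\]
Here $\Psi_i-v_{w_i}$ is a quadratic polynomial with Hessian $2\mathbb G$, which depends only on the station. Given centres $y_i^\ast$, let $\Psi_i$ be quadratic near $y_i^\ast$, with Hessian $\mathbb H_i$ and slope
\begin{equation}\label{eq:slope}
\nabla\Psi_i(y_i^\ast)=\mathbb L(y_{i-1}^\ast-2\eta_{w_{i-1}})+\mathbb Ly_{i+1}^\ast .
\end{equation}
In terms of the displacements $z_i=y_i-y_i^\ast$, the phase becomes, up to a constant,
\begin{equation}\label{eq:chain}
\sum_i\tfrac12\mathbb H_iz_i\cdot z_i-\sum_i\mathbb Lz_i\cdot z_{i+1}.
\end{equation}
To respect \eqref{eq:admissible}, we require $\mathbb H_i\geq\Lambda:=2+2\|\mathbb G\|+2\|\mathbb L\|$.

\begin{lemma}\label{lemma:chain}
There are $J\geq2$, $\alpha_\ast>0$, and symmetric matrices $\mathbb A$ and $\mathbb H_1,\dots,\mathbb H_J\geq\Lambda$, depending only on $D$ and $g_0$, with the following properties.
\begin{enumerate}
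\item Let $\mathbb Lz_{i+1}=\mathbb H_iz_i-\mathbb Lz_{i-1}$. Every polynomial of degree at most $D$ in $(z_0,z_1)$ can be written $\sum_{i=2}^J\tilde v_i(z_i)$, with polynomials $\tilde v_i$ of degree at most $D$.
\item Put $\mathbb H_{2J+2-i}=\mathbb H_i$. For $0<\alpha\leq\alpha_\ast$ there is $\mathbb H_{J+1}\geq\Lambda$, of size $\OO(1/\alpha)$, such that eliminating $z_1,\dots,z_{2J+1}$ from the terms of \eqref{eq:chain} that contain them leaves
\[
\tfrac12(\mathbb A-\alpha)z_0\cdot z_0-\alpha\,z_0\cdot z_{2J+2}+\tfrac12(\mathbb A-\alpha)z_{2J+2}\cdot z_{2J+2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a non-zero linear functional on homogeneous polynomials of degree $m\leq D$ annihilates those in each of $z_2,\dots,z_i$. Powers of linear forms span these polynomials. So its value on $l^m$ is a non-zero polynomial function of the linear form $l$. As $\theta\in\R^d$ and $\mathbb H_i>\Lambda$ vary, the forms
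\[
\theta\cdot\mathbb Lz_{i+1}=\mathbb H_i\theta\cdot z_i-\mathbb L\theta\cdot z_{i-1}
\]
fill a set with non-empty interior. We can thus choose $\mathbb H_i$ so that the polynomials in $z_{i+1}$ enlarge the span. After finitely many steps we get (1).

The quadratic form in $z_1,\dots,z_J$ is positive definite. Eliminating these variables leaves $\frac12\mathbb Az_0\cdot z_0-\mathbb Mz_0\cdot z_{J+1}+\frac12\mathbb A'z_{J+1}\cdot z_{J+1}$. The matrix $\mathbb M$ is invertible, because this expression generates a symplectic map. For (2), take $\mathbb H_{J+1}=\alpha^{-1}\mathbb M\mathbb M^{\ast}-2\mathbb A'$.
\end{proof}

We call such a sequence $w_0,\dots,w_{2J+2}$ a \emph{line} of coupling $\alpha$. Choose $B$ so that $(B+2)\alpha_\ast-2\mathbb A\geq\Lambda$. We make the wavelength depend on a parameter $s$, by setting
\[
W=K^{-\ell}(1+s)^{-1/2},\qquad\frac{\alpha_\ast W^2}{\hbar}=2\pi QK_1 .
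\]
Then $h=h_0/(1+s)$, and \eqref{eq:parameters} holds. We let $0\leq s\leq h_0^{k+5}$.

\subsubsection*{Layout}
The circuit consists of $2P$ rounds, arranged in a cycle. Each round starts at a station called its \emph{splitter}. For each $j$, a line of coupling $\alpha_\ast$, the \emph{branch} $j$, goes from the splitter to a station called the \emph{merger}. Then a line of coupling $\alpha=\alpha_\ast/(K_1(1-\tau^2))$, the \emph{trunk}, goes to the next splitter.

The branches of a round share the stations $w_0,w_1,w_{2J+1},w_{2J+2}$. Apart from these coincidences, all stations are distinct words of stage $k$. We assign them so that the first coordinate of $\eta_{w_2}$ increases with $j_1$, and that of $\eta_{w_{2J}}$ decreases with $j_1$.

The centres are $y_i^\ast=\eta_{w_i}$, except that in the branch $j$
\[
y_i^\ast=\eta_{w_i}+\delta^2\mathbb L^{-1}j\quad(i=1,\,2J+1),\qquad
y_i^\ast=\eta_{w_i}+\delta\,\mathbb L^{-2}j\quad(i=2,\,2J).
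\]
Here $\delta=K^{-C}$ is so small that all the offsets are less than $r_w/4$.

At splitters and mergers we take the Hessian $(B+2)\alpha_\ast+(1+\tau)\alpha-2\mathbb A$. For the branch $j$, we add $-B\alpha_\ast Wj/K$ to the slope \eqref{eq:slope} at these two stations. Put $y=\eta_w+Wx$ there, and compare lemma \ref{lemma:chain} (2) with \eqref{eq:model}. We find that the ideal operators of the branch $j$ and of the trunk are $\mathcal C_j$ and $\mathcal T$, up to constants. In this statement, the quadratic phase of a splitter or merger is divided between the adjacent lines.

\subsubsection*{Convexity}
At the four shared stations, we must fit the prescriptions for the different $j$ into one function $\Psi$ with $\nabla^2\Psi\geq\Lambda$. Additive constants are free for the moment.

At a splitter or merger, the branch $j$ prescribes a common quadratic polynomial plus $(\delta^2-B\alpha_\ast W/K)\,j\cdot y$. The coefficient is positive. So we can use a sum of convex functions of one coordinate, whose derivatives are staircases. We make $\Psi$ agree with the prescription on the cell $|Kx-j|_\infty\leq1/4$.

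At $w_1$, the slope \eqref{eq:slope} is $\text{const}+\mathbb L\eta_{w_2}+\delta^{-1}y_1^\ast$. Also, $\mathbb Le_1\cdot y_1^\ast=\text{const}+\delta^2j_1$. By our ordering, there is a convex function of $\mathbb Le_1\cdot y$ that has $\mathbb L\eta_{w_2}$ as a subgradient at $y_1^\ast$, for every $j$.

Subtract the common quadratic form with Hessian $\mathbb H_1$. The remaining slopes are then subgradients of a function with Hessian at least $\delta^{-1}-\mathbb H_1\geq I$. At its own centre, each of the corresponding supporting affine functions exceeds all the others by at least $c\delta^4$. Their maximum is therefore affine on a ball of radius $K^{-C}\gg W^{1/2}$ around each centre. We mollify this maximum and add back the quadratic form. The station $w_{2J+1}$ is treated in the same way, with $-\mathbb L\eta_{w_{2J}}$ in place of $\mathbb L\eta_{w_2}$.

We have now defined functions $v_w$ with $\nabla^2v_w\geq2I$ and $\|v_w\|_{C^k}\lesssim W^{-k}$ on $D(\eta_w,3r_w)$.

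\subsubsection*{Constant phases}
The ideal operator of each line differs from $\mathcal C_j$ or $\mathcal T$ by a factor $e^{-i\vartheta/h}$. Here $\vartheta$ is a sum of classical actions, of size $\OO(\log K)$, and of bounded multiples of $h$. In particular $\vartheta,\partial_s\vartheta\lesssim1$. After subtracting $2\pi mh$, with an integer $m$ independent of $s$, we have $|\vartheta|\leq4h$ and still $\partial_s\vartheta\lesssim1$.

Put $\vartheta_w=\vartheta$ at one unshared station of each line, and $\vartheta_w=0$ elsewhere. Let $A=1+\max|\partial_s\vartheta_w|$, the maximum being over $w$ and $s$. The lenses will be
\begin{equation}\label{eq:lenses}
V_w=\chi_w(y)\big(As+\vartheta_w+p^2v_w+p^2\tilde v_w\big).
\end{equation}
Here $\chi_w\geq0$ is supported in $D(\eta_w,3r_w)$ and equals $1$ on $D(\eta_w,2r_w)$. The polynomials $\tilde v_w$ are corrections, chosen below.

\subsubsection*{The wedge}
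The term $As$ will make the lenses increase with $s$. Over a full tour it produces the phase $e^{i\epsilon/h}$, where $\epsilon=2P(4J+4)As$. We cancel this phase by a perturbation with very small support.

Let $w$ be the first splitter. Let $\tilde\chi(y)$ be a cutoff, independent of $s$, that equals $1$ within $KW/Q$ of the cubes of lemma \ref{lemma:model} (3), transported by $y=\eta_w+Wx$. We take its support of measure $\lesssim Q^{-d}$. Let $\chi_2$ be a smooth function, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Define
\[
G(t,y)=I_{\epsilon\chi_2((t-t_1)/h_0)}(t,y),\qquad g'=\tilde\chi\,(G^\ast g_0-g_0).
\]
As $I_\epsilon$ is an isometry, $g'$ is supported in $|t-t_1|\leq h_0$. Consequently
\begin{equation}\label{eq:wedge}
\|g'\|_{C^k}\lesssim h^4,\qquad\|\partial_sg'\|_\infty\lesssim h^{-1},\qquad\|\partial_sg'\|_{L^1}\lesssim Q^{-d}.
\end{equation}
Suppose that $\cP f$ is negligible in this slab wherever $\tilde\chi\neq1$. Then $G^\ast\cP f$ is an approximate solution for $g_0+g'$, and the wedge acts on it as in lemma \ref{lemma:steps} (2). When $s=0$ there is no wedge, and no condition on $f$.

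\subsubsection*{Corrections}
We now restore the factors $E(q)$. We append $E(q_\ast)$ to the last trunk. We begin each branch of the first round with $E(q_\ast)^{-1}$, followed by the pull-back by $I_\epsilon$. We set aside the scalars $e^{iAs/h}$ and $e^{-i\epsilon/h}$, which cancel over a tour.

Fix a line, and a linear right inverse of the map in lemma \ref{lemma:chain} (1). A real polynomial $q$ with $|q|\leq p^{3/4}$ then determines corrections $\tilde v_{w_i}$, for $2\leq i\leq J$. These stations belong to no other line. Use rules (a)--(c) to move the corrections and all the other factors to the beginning of the line. The ideal maps have norms $\lesssim1$, so the operator of the line is
\[
\approx\mathcal C_jE\big(q+e(q,s)\big)\qquad\text{or}\qquad\approx\mathcal TE\big(q+e(q,s)\big).
\]
The polynomial $e$ collects the errors of lemma \ref{lemma:steps} and the higher terms in (c). It is smooth in $(q,s)$, and
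\[
e\lesssim p,\qquad\partial_qe\lesssim p^{3/4},\qquad\partial_se\lesssim1/p .
\]
By the contraction principle, $q+e(q,s)=0$ has a smooth solution $q(s)$, with $q\lesssim p$ and $\partial_sq\lesssim1/p$. We make this choice on every line.

The lenses \eqref{eq:lenses} now satisfy $\|V\|_{C^k}\lesssim p^2W^{-k}$, and $\nabla^2V_w\geq p^2I$ on $D(\eta_w,2r_w)$. Together with \eqref{eq:wedge}, this gives \eqref{eq:admissible}. We have constructed a perturbation of stage $k$ and size $p$, which tends to $0$ in $C^k$ as $K\to\infty$. Since $p^2\partial_s(v_w+\tilde v_w)=o(1)$ in $C^2$, it also satisfies
\begin{equation}\label{eq:monotone}
\partial_sV\geq0,\qquad\|\partial_sV\|_{C^2}\lesssim1 .
\end{equation}

\subsection{End of the proof}

Let $g(s)$ be the metric obtained by adding this perturbation to the earlier stages, and put $\lambda_s^2=h^{-2}+d^2/4$.

Given $\psi\in\mathcal E$, start at the first splitter with the wave for which $E(q_\ast)\hat f$ is the rescaled $\phi_0$, multiplied by the appropriate quadratic phase. Send the piece $\phi_{0,j}$ along the branch $j$. By lemma \ref{lemma:model} (2), it only meets the cell $j$ of the splitter and of the merger. So it sees a polynomial lens at every station. It never meets the earlier stages, which use other channels. Add the pieces at the merger, follow the trunk, and continue.

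By lemma \ref{lemma:model} (1), the wave returns to its initial value after $2P$ rounds. Gluing the local solutions with cutoffs, we obtain a function $u_\psi$ on $M$, linear in $\psi$, with
\begin{equation}\label{eq:quasimode}
\|u_\psi\|\geq c\|\psi\|,\qquad\|(\Delta_{g(s)}+\lambda_s^2)u_\psi\|\leq h^{L+1}\|\psi\| .
\end{equation}
The lower bound comes from the part of the box over the first splitter, which no other beam crosses. For $s=0$, \eqref{eq:quasimode} holds for all $\psi\in\mathcal E$. For all $s$, it holds for the vector of lemma \ref{lemma:model} (3). Indeed, by lemma \ref{lemma:steps} (4) and pseudolocality, that wave is negligible in the slab wherever $\tilde\chi\neq1$, because $KW/Q\geq\hbar/W$.

Let $\mu_m(s)$ be the ordered eigenvalues of $g(s)$. By \eqref{eq:quasimode}, at least $cQ^d$ of the $\mu_m(0)$ lie within $h^L$ of $\lambda_0^2$. By \eqref{eq:wedge}, \eqref{eq:monotone} and the min-max principle, eigenvalues of size $\OO(h^{-2})$ are Lipschitz in $s$, with constant $\lesssim h^{-3}$. So they move by $\lesssim h^{k+2}$ over our whole interval.

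For each $s$, some $\mu_m(s)$ lies within $h^L$ of $\lambda_s^2$, and necessarily $m\leq Ch^{-n}$. By the pigeonhole principle, one index $m$ works for two parameters with $s''-s'\geq ch^{k+5+n}$. Since $\partial_s\lambda_s^2\geq2h_0^{-2}$ and $L=k+n+10$,
\[
\mu_m(s'')-\mu_m(s')>h_0^{-2}(s''-s').
\]
We can therefore choose $s$ at which all the ordered eigenvalues are differentiable and $\dot\mu_m(s)\geq h_0^{-2}$. Put $\lambda^2=\mu_m(s)$.

Ordered eigenvalues that coincide at $s$, and are differentiable there, have the same derivative. The first variation form is thus scalar on the eigenspace of $\lambda^2$. \emph{Every} eigenfunction $u$ in this space satisfies
\[
h_0^{-2}\leq\int_M\Big(-\dot g(\nabla u,\nabla u)+\tfrac12(\Tr\dot g)\big(|\nabla u|^2-\lambda^2u^2\big)\Big).
\]

Split $\dot g$ into the parts coming from the lenses and from the wedge. The first is non-negative by \eqref{eq:monotone}. Using $|\nabla u|^2-\lambda^2u^2=\frac12\Delta(u^2)$ and integrating by parts, we see that its contribution is at most $K^C$. For the wedge we use \eqref{eq:wedge} and the elliptic estimate $\|\nabla u\|_\infty\leq C\lambda\|u\|_\infty$. We get
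\[
h^{-2}\lesssim Q^{-d}h^{-2}\|u\|_\infty^2,\qquad\text{that is,}\qquad Q^d\lesssim\|u\|_\infty^2 .
\]

Finally, \eqref{eq:parameters} gives $Q\geq p^3/h\geq h^{-1+3/k}$, and the factors $K^C$ are at most $h^{-1/k}$. For large $K$ it follows that $\|u\|_\infty^2>\lambda^{d(1-5/k)}$. Likewise $cQ^d>\lambda^{d(1-5/k)}$, and the $cQ^d$ eigenvalues found above lie at distance less than $\lambda^{-k}$ from $\lambda^2$. This proves lemma \ref{lemma:main} (2), and with it theorem \ref{thm:new}. \qed

\begin{thebibliography}{FNDB03}

\bibitem[BBB87]{BBB} W.~Ballmann, M.~Brin, and K.~Burns. On surfaces with no conjugate points. \emph{J. Differential Geom.}, 25:249--273, 1987.

\bibitem[B\'er77]{Ber} P.~H. B\'erard. On the wave equation on a compact Riemannian manifold without conjugate points. \emph{Math. Z.}, 155:249--276, 1977.

\bibitem[BHW11]{BHW} N.~Bergeron, F.~Haglund, and D.~T. Wise. Hyperplane sections in arithmetic hyperbolic manifolds. \emph{J. London Math. Soc.}, 83:431--448, 2011.

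\bibitem[BDB00]{BDB} F.~Bonechi and S.~De~Bi\`evre. Exponential mixing and $|\ln\hbar|$ time scales in quantized hyperbolic maps on the torus. \emph{Comm. Math. Phys.}, 211:659--686, 2000.

\bibitem[Bon17]{Bon} Y.~Bonthonneau. The $\Theta$ function and the Weyl law on manifolds without conjugate points. \emph{Doc. Math.}, 22:1275--1283, 2017. Preprint title: A lower bound for the $\Theta$ function on manifolds without conjugate points.

\bibitem[Bur92]{Bur} K.~Burns. The flat strip theorem fails for surfaces with no conjugate points. \emph{Proc. Amer. Math. Soc.}, 115:199--206, 1992.

\bibitem[CEG23]{CEG} D.~Chen, A.~Erchenko, and A.~Gogolev. Riemannian Anosov extension and applications. \emph{J. \'Ec. polytech. Math.}, 10, 2023.

\bibitem[FNDB03]{FND} F.~Faure, S.~Nonnenmacher, and S.~De~Bi\`evre. Scarred eigenstates for quantum cat maps of minimal periods. \emph{Comm. Math. Phys.}, 239:449--492, 2003.

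\bibitem[GTS07]{GTS} S.~Gonchenko, D.~Turaev, and L.~Shilnikov. Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps. \emph{Nonlinearity}, 20:241--275, 2007.

\bibitem[Gul75]{Gul} R.~Gulliver. On the variety of manifolds without conjugate points. \emph{Trans. Amer. Math. Soc.}, 210:185--201, 1975.

\bibitem[Has10]{Has} A.~Hassell. Ergodic billiards that are not quantum unique ergodic. \emph{Ann. of Math.}, 171:605--618, 2010.

\bibitem[HT15]{HT} A.~Hassell and M.~Tacy. Improvement of eigenfunction estimates on manifolds of nonpositive curvature. \emph{Forum Math.}, 27:1435--1451, 2015.

\bibitem[Hej76]{Hej} D.~A. Hejhal. \emph{The Selberg trace formula for $PSL(2,\R)$, Vol.~I}. Lecture Notes in Math. 548, Springer, 1976.

\bibitem[JPT08]{JPT} D.~Jakobson, I.~Polterovich, and J.~A. Toth. A lower bound for the remainder in Weyl's law on negatively curved surfaces. \emph{Int. Math. Res. Not.}, 2008. arXiv:math/0612250.

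\bibitem[KK23]{KK} E.~Kim and R.~Koirala. Bounds on eigenfunctions of quantum cat maps. arXiv:2302.08608, 2023.

\bibitem[KT72]{KT} W.~Klingenberg and F.~Takens. Generic properties of geodesic flows. \emph{Math. Ann.}, 197:323--334, 1972.

\bibitem[Lun64]{Lun} R.~K. Luneburg. \emph{Mathematical theory of optics}. University of California Press, 1964.

\bibitem[RS94]{RS} Z.~Rudnick and P.~Sarnak. The behaviour of eigenstates of arithmetic hyperbolic manifolds. \emph{Comm. Math. Phys.}, 161:195--213, 1994.

\bibitem[Sco78]{Sco} P.~Scott. Subgroups of surface groups are almost geometric. \emph{J. London Math. Soc.}, 17:555--565, 1978.

\bibitem[SZ02]{SZ} J.~Sj\"ostrand and M.~Zworski. Quantum monodromy and semi-classical trace formulae. \emph{J. Math. Pures Appl.}, 81:1--33, 2002.

\bibitem[Zel09]{Zel} S.~Zelditch. Recent developments in mathematical quantum chaos. arXiv:0911.4312, 2009.

\bibitem[Zha26]{Zha} C.~Zhang. Sharp logarithmic improvements for spectral projections. arXiv:2612.01971, 2026.

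\bibitem[Zwo12]{Zwo} M.~Zworski. \emph{Semiclassical analysis}. Graduate Studies in Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}
\end{document}
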